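\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\item \underline{\bf Step #1:}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Blow-up for the 2D cubic NLS in a domain]{Blow-up near the ground state for the focusing 2D cubic NLS equation in a domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing cubic Schr\"odinger equation in a planar domain with the Dirichlet condition, for data whose mass exceeds that of the Euclidean ground state by a small amount $\alpha$. In the whole plane, Merle and Rapha\"el showed that negative energy forces blow-up in finite time, with the log-log upper bound on the rate. We prove this in every bounded Lipschitz domain and in every simply connected domain, with no assumption of star-shapedness, symmetry or initial concentration, and we show that the blow-up point is never on the boundary. Outside an obstacle the same holds if the energy is below $-e^{-c/\alpha}$, and this condition is sharp up to the value of $c$. For arbitrary energy, blow-up at a boundary point requires a rate of at least $|\log(T-t)|/(T-t)$. The main point is that the force exerted by the boundary on the soliton has a sign, by the maximum principle, whatever the shape of the domain.
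\end{abstract}

\maketitle

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

Let $\Omega\subsetneq\R^2$ be a nonempty open set. This paper concerns the focusing cubic Schr\"odinger equation in $\Omega$ with the Dirichlet condition:
\begin{equation}\tag{NLS$_\Omega$}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u+|u|^2u=0, & (t,x)\in\R\times\Omega,\\
u(t,x)=0, & (t,x)\in\R\times\partial\Omega,\\
u(0,x)=u_0(x), & x\in\Omega .
\end{cases}
\end{equation}
The data belong to $H^1_0(\Omega)$, which we regard as a closed subspace of $H^1(\R^2)$ by extending functions by zero.

For any open set $\Omega$ and any $u_0\in H^1_0(\Omega)$ there is a unique maximal solution $u\in C([0,T),H^1_0(\Omega))\cap C^1([0,T),H^{-1}(\Omega))$, see \cite[Section 3.6]{Caz}. If $T<\infty$, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T$. The mass and the energy,
\[
M[u]=\int|u|^2,\qquad E[u]=\frac12\int|\nabla u|^2-\frac14\int|u|^4,
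\]
do not depend on time. The momentum is not conserved.

The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ of the Euclidean equation preserves the mass, so the problem is $L^2$-critical. Let $Q\in H^1(\R^2)$ be the positive radial solution of $\Delta Q-Q+Q^3=0$, see \cite{Kw}. The sharp Gagliardo--Nirenberg inequality \cite{We83} reads
\begin{equation}\label{GN}
E[f]\geq\frac12\Big(1-\frac{M[f]}{M[Q]}\Big)\|\nabla f\|_{L^2}^2,\qquad f\in H^1(\R^2).
\end{equation}
Hence solutions with $M[u_0]<M[Q]$ are global, in any domain. In the whole plane, the following is known just above this mass.

\begin{theo}[Merle and Rapha\"el \cite{MR03,MR05}, with \cite{FMR}]\label{T:MR}
There is $\alpha^*>0$ such that every $H^1$ solution on $\R^2$ with $M[u_0]<M[Q]+\alpha^*$ and $E[u_0]<0$ blows up at a finite time $T$, and for $t$ close to $T$,
\begin{equation}\label{loglog}
\|\nabla u(t)\|_{L^2}\leq C\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2}.
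\end{equation}
\end{theo}

The matching lower bound is proved in \cite{MR06}. For arbitrary energy, Rapha\"el \cite{Ra} showed that a blow-up solution in this mass range satisfies either \eqref{loglog} or $\|\nabla u(t)\|_{L^2}\geq c/(T-t)$.

Less is known in a domain. The virial identity contains a boundary term, which has a favorable sign when $\Omega$ is star-shaped. In that case Kavian \cite{Ka} obtained blow-up for negative energy, by an argument that gives neither the rate nor the location of the singularity. Outside a convex obstacle the sign is unfavorable, and Landoulsi \cite{La} proved blow-up for higher powers or under symmetry assumptions. In general domains, the known blow-up solutions are constructed from data that are already strongly concentrated at an interior point. Burq, G\'erard and Tzvetkov \cite{BGT} obtained solutions of mass $M[Q]$ in this way. Planchon and Rapha\"el \cite{PR} obtained an open set of log-log solutions, and also proved rigidity results for a class of solutions assumed to blow up. Concerning the boundary, Banica \cite{Ba} showed that a solution of mass exactly $M[Q]$ which concentrates at a boundary point of a smooth bounded domain satisfies $(T-t)\|\nabla u(t)\|_{L^2}\to\infty$.

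Our aim is to determine whether Theorem \ref{T:MR} holds in a domain, for all data, and whether the singularity can reach the boundary. To our knowledge, finite time blow-up was open for smooth bounded domains that are not star-shaped, and the bound \eqref{loglog} was open even for the disc.

We need no regularity of $\partial\Omega$. We only assume that for some $r_0\in(0,\infty]$,
\begin{equation}\label{H}
\text{every connected component of }\R^2\setminus\Omega\text{ has diameter at least }r_0 .
\end{equation}
Let $\mu(\Omega)\geq0$ be the bottom of the spectrum of the Dirichlet operator $-\Delta$. We say that $u$ \emph{concentrates at} $X_*$ if
\[
\liminf_{t\to T}\int_{|x-X_*|<R}|u(t,x)|^2\,dx>\frac12M[u]\quad\text{for all }R>0.
\]
There is at most one such point. Our main result is the following.

\begin{main}\label{T:1}
There are absolute constants $\alpha_0,c_0>0$ with the following property. Let $\Omega$ satisfy \eqref{H}, let $0<\alpha\leq\alpha_0$, and let $u_0\in H^1_0(\Omega)\setminus\{0\}$ be such that
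\begin{equation}\label{hyp}
M[u_0]\leq M[Q]+\alpha,\qquad E[u_0]\leq0,\qquad \mu(\Omega)+|E[u_0]|>r_0^{-2}e^{-c_0/\alpha}.
\end{equation}
Then the solution $u$ blows up at a finite time $T$, concentrates at an interior point $X_*\in\Omega$, and satisfies \eqref{loglog} for $t$ close to $T$, with an absolute constant $C$.
\end{main}

By time reversal, the same is true for negative times. Here are the three main cases.
\begin{itemize}
\item If $\Omega$ is a bounded Lipschitz domain, then $r_0>0$ and $\mu(\Omega)>0$. The last condition in \eqref{hyp} is automatic for $\alpha\leq\alpha^*(\Omega)$, and all nonzero data with $E[u_0]\leq0$ in this mass range are covered.
\item If $\Omega$ is simply connected, then $r_0=\infty$. All data with $E[u_0]<0$ are covered, and the mass range does not depend on $\Omega$.
\item If $\Omega$ is the exterior of finitely many compact connected obstacles of diameter at least $r_0$, the condition is $E[u_0]<-r_0^{-2}e^{-c_0/\alpha}$.
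\end{itemize}

The last condition in \eqref{hyp} cannot be removed, and it is optimal up to the value of $c_0$. In particular, the literal analog of Theorem \ref{T:MR} is false outside a disc.

\begin{prop}\label{P:sharp}
There is $C_0>0$ such that for small $\alpha>0$ and $e^{C_0/\alpha}\leq R\leq\infty$, the equation in $\Omega=\{1<|x|<R\}$ has a global solution, bounded in $H^1_0(\Omega)$, with $M[u]=M[Q]+\alpha$ and $E[u]\leq-e^{-C_0/\alpha}$.
\end{prop}

Our second theorem makes no assumption on the energy. It extends the dichotomy of \cite{Ra} to domains. It also extends the boundary estimate of \cite{Ba} above the minimal mass and makes it quantitative.

\begin{main}\label{T:2}
Let $\Omega$ satisfy \eqref{H}, and let $u$ be a solution of \eqref{NLS} with $M[u_0]\leq M[Q]+\alpha_0$ and $T<\infty$. Then $u$ concentrates at a point $X_*\in\overline\Omega$. Either $X_*\in\Omega$ and \eqref{loglog} holds for $t$ close to $T$, or $\|\nabla u(t)\|_{L^2}\geq c_u/(T-t)$ for $t$ close to $T$, with $c_u>0$. If $X_*\in\partial\Omega$, then for $t$ close to $T$,
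\begin{equation}\label{bdryrate}
\|\nabla u(t)\|_{L^2}\geq c_u\,\frac{|\log(T-t)|}{T-t}.
\end{equation}
\end{main}

We do not prove the lower bound matching \eqref{loglog}, nor do we discuss whether boundary blow-up occurs. Like Theorem \ref{T:MR}, our results use the spectral property of \cite{FMR}, stated below as Theorem \ref{T:spec}, whose published proof relies on numerical computations.

The proofs follow the local virial method of \cite{MR03,MR05} and use the monotonicity of $b/\lambda$ as in \cite{Ra}. Since the momentum cannot be set to zero, we add a Galilean parameter to the modulation, as in \cite{RS}. We also use a technique from the work of Duyckaerts, Landoulsi and Roudenko \cite{DLR} on threshold scattering outside an obstacle. After extension by zero, the Dirichlet condition bounds the tail of the soliton at the boundary by the distance from the solution to $Q$.

That bound is not sufficient here. If the soliton is at distance $\rho$ from the boundary in rescaled variables, then the interaction energy $\cI$ is roughly $e^{-2\rho}$. The boundary term in the virial estimate is at least $\rho\,\cI/2$, so it cannot be absorbed by the energy and its sign must be found. To do so, we replace each test function in the orthogonality conditions by its $H^1$ projection on $H^1_0$. Such projections are classical for spike solutions of elliptic equations, see \cite{NW}. With this choice the normal derivative of $u$ never appears, and the maximum principle shows that the leading boundary term pushes the soliton towards collapse. The geometry of $\Omega$ plays no role in this step.

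Section \ref{S:prelim} collects what we need on the ground state, the virial quadratic form and the projection. In Section \ref{S:mod} we decompose the solution and prove the virial estimate. Section \ref{S:blow} contains the proofs of the theorems: we control the scale in \S\ref{SS:scale} and the translation in \S\ref{SS:trans}, obtain the rates in \S\ref{SS:rate}, and conclude in \S\ref{SS:end}, where Proposition \ref{P:sharp} is also proved.

\medskip

\textbf{Notation.} Integrals and norms are taken over $\R^2$ unless stated otherwise. We set $(f,g)=\re\int f\bar g$ and $(f,g)_{H^1}=(\nabla f,\nabla g)+(f,g)$. The real and imaginary parts of a function $f$ are $f_1$ and $f_2$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$ and $\Lambda=1+y\cdot\nabla$, which is antisymmetric. The constants $C,c>0$, and those implied by $O(\cdot)$ and $\approx$, are absolute. The constants $C_u,c_u>0$ may depend on $u$ and $\Omega$.

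\section{Preliminaries}\label{S:prelim}

\subsection{Properties of the ground state}
We have $E[Q]=0$ and
\begin{equation}\label{Qdecay}
Q(y)\approx\langle y\rangle^{-1/2}e^{-|y|},\qquad|\nabla^kQ|\leq C_kQ,\qquad\lim_{r\to\infty}\frac{Q'(r)}{Q(r)}=-1 .
\end{equation}
Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Then $L_+\Lambda Q=-2Q$, and $L_+$ has no radial kernel. Moreover, if $g\in H^1$ and $(g_1,|y|^2Q)=(g_1,y_jQ)=(g_2,Q)=0$ for $j=1,2$, then
\begin{equation}\label{Lcoer}
(L_+g_1,g_1)+(L_-g_2,g_2)\geq c\|g\|_{H^1}^2-C(g_1,Q)^2 .
\end{equation}
See \cite{We85,Kw}. The next lemma is standard.

\begin{lem}\label{L:close}
Let $\alpha>0$ be small, and let $f\in H^1\setminus\{0\}$ satisfy $M[f]\leq M[Q]+\alpha$ and $E[f]\leq\alpha\|\nabla f\|_{L^2}^2$. Then there are $\lambda_0>0$, $X_0\in\R^2$ and $\gamma_0\in\R$ such that
\[
\|e^{-i\gamma_0}\lambda_0f(\lambda_0\cdot+X_0)-Q\|_{H^1}^2\leq C\alpha .
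\]
\end{lem}

\begin{proof}
Call $g$ the function inside the norm. By the variational characterization of $Q$ and concentration-compactness (see \cite{MR05,Ra}), we can arrange that $\|g\|_{H^1}=o(1)$ as $\alpha\to0$. A small change of the parameters then gives the orthogonality conditions of \eqref{Lcoer}. By \eqref{GN}, $|M[f]-M[Q]|\leq C\alpha$, so $(g_1,Q)=O(\alpha+\|g\|_{L^2}^2)$. Finally,
\[
C\alpha\geq2E[Q+g]+M[Q+g]-M[Q]=(L_+g_1,g_1)+(L_-g_2,g_2)+O(\|g\|_{H^1}^3),
\]
and \eqref{Lcoer} gives the result.
\end{proof}

We use the following variant of the almost self-similar profiles of \cite{MR03}.

\begin{lem}\label{L:prof}
For small $|b|$ there are smooth real radial functions $P_b$, of class $C^1$ in $b$, such that for all $k\geq0$,
\begin{equation}\label{Pb}
|\nabla^k(P_b-Q)|\leq C_kb^2e^{-0.95|y|},\qquad|\nabla^k\partial_bP_b|\leq C_k|b|e^{-0.95|y|}.
\end{equation}
Moreover, for some $c_1>0$, the function $\Psi_b=\Delta P_b-P_b+\frac{b^2}4|y|^2P_b+P_b^3$ satisfies
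\begin{equation}\label{Psi}
|\Psi_b|+|\nabla\Psi_b|\leq Ce^{-c_1/|b|}e^{-|y|/2}.
\end{equation}
\end{lem}

\begin{proof}
For $\sigma\in\{0.95,0.99\}$, let $B_\sigma$ be the space of radial continuous functions with $\sup e^{\sigma|y|}|f|<\infty$. On $B_\sigma$ the operator $(1-\Delta)^{-1}$ is bounded and $(1-\Delta)^{-1}Q^2$ is compact. As $L_+$ has no radial kernel, $L_+^{-1}$ is bounded on $B_\sigma$. Fix $\kappa>0$ with $\kappa^2\|L_+^{-1}\|\leq\frac14$ on both spaces.

Let $0\leq\chi\leq1$ be smooth and radial, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$. Set $V_b=\frac14b^2|y|^2\chi(by/\kappa)$. Then $0\leq V_b\leq\kappa^2$ and $\|V_bQ\|_{B_{0.99}}\leq Cb^2$. By contraction, the equation
\[
\zeta=L_+^{-1}\big(V_bQ+V_b\zeta+3Q\zeta^2+\zeta^3\big)
\]
has a solution with $\|\zeta\|_{B_{0.99}}\leq Cb^2$. The function $P_b=Q+\zeta$ solves $\Delta P_b-P_b+V_bP_b+P_b^3=0$.

Since $|\partial_bV_b|\leq C|b||y|^2$, difference quotients in $b$ converge in $B_{0.95}$, and $\|\partial_bP_b\|_{B_{0.95}}\leq C|b|$. Local elliptic estimates give \eqref{Pb} for all $k$. Finally, $\Psi_b=(\frac14b^2|y|^2-V_b)P_b$ vanishes for $|y|\leq\kappa/|b|$, which gives \eqref{Psi}.
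\end{proof}

We write $P=P_b$, $\Psi=\Psi_b$, and
\[
L_+^b=-\Delta+1-\tfrac{b^2}4|y|^2-3P^2,\qquad L_-^b=-\Delta+1-\tfrac{b^2}4|y|^2-P^2 .
\]
Direct computations give
\begin{gather}
-L_+^b\Lambda P=2P-b^2|y|^2P+(\Lambda+2)\Psi,\label{id1}\\
L_-^b(|y|^2P)=-4\Lambda P-|y|^2\Psi,\qquad L_-^b(y_jP)=-2\partial_jP-y_j\Psi,\label{id2}\\
\int\Big(|\nabla P|^2+\frac{b^2}4|y|^2P^2-\frac12P^4\Big)=-(\Psi,\Lambda P).\label{id3}
\end{gather}

\subsection{Coercivity property}
For $\eps\in H^1$, define
\[
\cN(\eps)^2=\int|\nabla\eps|^2+\int|\eps|^2e^{-|y|},\qquad H(\eps)=\int|\nabla\eps|^2+\int Q\,(y\cdot\nabla Q)(3\eps_1^2+\eps_2^2).
\]
By the logarithmic Hardy inequality,
\begin{equation}\label{hardy}
\|e^{-\kappa|y|}\eps\|_{H^1}\leq C_\kappa\,\cN(\eps)\quad\text{for all }\kappa>0 .
\end{equation}

\begin{theo}[Spectral property, \cite{FMR}]\label{T:spec}
Let $\eps\in H^1(\R^2)$. Assume that $\eps_1$ is orthogonal in $L^2$ to $Q$, $\Lambda Q$, $y_1Q$, $y_2Q$, and that $\eps_2$ is orthogonal to $\Lambda Q$, $\Lambda^2Q$, $\partial_1Q$, $\partial_2Q$. Then $H(\eps)\geq c\,\cN(\eps)^2$.
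\end{theo}

As in \cite{MR03}, the form that appears in the virial estimate is
\[
\widetilde H(\eps)=H(\eps)-\frac{(\eps_1,L_+\Lambda^2Q)(\eps_1,\Lambda Q)}{\|\Lambda Q\|_{L^2}^2}.
\]

\begin{lem}\label{L:coer}
Let $\mathcal S=\{Q,\ |y|^2Q,\ y_jQ,\ i\Lambda Q,\ i\Lambda^2Q,\ i\partial_jQ:\ j=1,2\}$. Then for all $\eps\in H^1$,
\[
\widetilde H(\eps)\geq c\,\cN(\eps)^2-C\sum_{\phi\in\mathcal S}(\eps,\phi)^2 .
\]
\end{lem}

\begin{proof}
The form $\widetilde H$ is bounded for the norm $\cN$. After subtracting the $L^2$ projection on the real span of $\mathcal S$, we may therefore assume that $\eps$ is orthogonal to $\mathcal S$. Write $\eps=\tilde\eps+a\Lambda Q$ with $a\in\R$ and $(\tilde\eps_1,\Lambda Q)=0$. Then Theorem \ref{T:spec} applies to $\tilde\eps$.

The operator $\mathcal L=-\Delta+3Q\,(y\cdot\nabla Q)$ equals $\frac12[L_+,\Lambda]$, so $2\mathcal L\Lambda Q=L_+\Lambda^2Q+2\Lambda Q$. Also $(\Lambda Q,L_+\Lambda^2Q)=2\|\Lambda Q\|_{L^2}^2$. Hence
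\[
H(\eps)=H(\tilde\eps)+a(\tilde\eps_1,L_+\Lambda^2Q)+2a^2\|\Lambda Q\|_{L^2}^2=H(\tilde\eps)+a(\eps_1,L_+\Lambda^2Q).
\]
This means that $\widetilde H(\eps)=H(\tilde\eps)\geq c\,\cN(\tilde\eps)^2$. Since $(\eps_1,|y|^2Q)=0$ and $(\Lambda Q,|y|^2Q)=-\|yQ\|_{L^2}^2$, we have $|a|\leq C\cN(\tilde\eps)$, and the lemma follows.
\end{proof}

\subsection{The Dirichlet projection}\label{SS:proj}
Let $\omega\subsetneq\R^2$ be open and set $\rho=\dist(0,\R^2\setminus\omega)$. Let $G:L^2\to H^1_0(\omega)$ be the inverse of $1-\Delta$ with the Dirichlet condition. Let $\Pi$ be the orthogonal projection in $H^1(\R^2)$ onto the orthogonal complement of $H^1_0(\omega)$. Thus $(1-\Delta)\Pi\phi=0$ in $\omega$, and
\begin{equation}\label{proj}
\phi-\Pi\phi=G(1-\Delta)\phi\in H^1_0(\omega)\quad\text{for }\phi\in H^2 .
\end{equation}
We fix $\theta=9/10$ and define
\[
h=\Pi Q,\qquad\cI=\|h\|_{H^1}^2=(Q^3,h),\qquad\cJ=-(Q^3,\Pi\Lambda Q).
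\]
Note that $\cI^{1/2}$ is the distance from $Q$ to $H^1_0(\omega)$. All the constants below are independent of $\omega$.

\begin{lem}\label{L:proj}
We have $0\leq h\leq Q$. If $\phi\in H^1$ is real and $|\phi|\leq Q^\theta$, then
\begin{equation}\label{point}
|\Pi\phi|\leq h^\theta,\qquad|G\Pi\phi|\leq10\,h^\theta .
\end{equation}
Furthermore,
\begin{equation}\label{hint}
\int Q^\theta h^\theta\leq C\cI^{2/3},\qquad\|Q^{-1/5}h^\theta\|_{L^2}\leq C\cI^{1/4}.
\end{equation}
Finally, if $\rho$ is larger than an absolute constant, then
\begin{equation}\label{sign}
\|h\|_{L^\infty}+\cI\leq Ce^{-\rho},\qquad\frac\rho2\,\cI\leq\cJ\leq C\cI^{2/3}.
\end{equation}
\end{lem}

\begin{proof}\leavevmode
\begin{itemize}
\step1 Maximum principle.

Let $k\geq0$, and let $\phi\in H^1$ be real with $\phi\leq k$ outside a compact subset of $\omega$. We claim that $\Pi\phi\leq k$. The function $g=(\Pi\phi-k)_+\in H^1$ satisfies $0\leq g\leq(\phi-k)_++|\phi-\Pi\phi|$. The right-hand side is in $H^1_0(\omega)$, hence so is $g$. Therefore $0=(\Pi\phi,g)_{H^1}\geq\|g\|_{H^1}^2$, which proves the claim.

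In particular $\Pi$ preserves order, and $h\geq0$. Also $Q-h=G(Q^3)\geq0$.

\step2 Proof of \eqref{point}.

By concavity, $\pm\phi-\theta a^{\theta-1}Q\leq(1-\theta)a^\theta$ for all $a>0$. Step 1 gives $|\Pi\phi|\leq\theta a^{\theta-1}h+(1-\theta)a^\theta$. The infimum over rational $a$ is $h^\theta$.

On each component of $\omega$, the function $h$ is smooth and either zero or positive. Since $\Delta h=h$, we have $(1-\Delta)h^\theta\geq(1-\theta)h^\theta$ there. Comparison on smooth relatively compact open sets that exhaust $\omega$ gives $G(h^\theta)\leq h^\theta/(1-\theta)$.

\step3 Proof of \eqref{hint}.

The kernel of $(1-\Delta)^{-1}$ on $\R^2$ decays like $Q$, so $g=(1-\Delta)^{-1}Q^{3/2}$ satisfies $g\leq CQ$. By Step 1,
\[
(Q^{3/2},h)=(g,\Pi Q)_{H^1}=(\Pi g,Q)_{H^1}=(\Pi g,Q^3)\leq C\cI .
\]
Since $h\leq Q$, we have $Q^\theta h^\theta\leq(Q^{3/2}h)^{2/3}Q^{2/15}$ and $Q^{-1/5}h^\theta\leq Q^{1/5}h^{1/2}$. H\"older's inequality and $\|h\|_{L^2}\leq\cI^{1/2}$ give both bounds.

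\step4 Proof of \eqref{sign}.

For $\rho$ large and $|y|\geq\rho-1$, \eqref{Qdecay} gives $Q\leq Ce^{-\rho}$ and $\Lambda Q+\frac\rho2Q\leq0$. By Step 1, $h\leq Ce^{-\rho}$ and $-\Pi\Lambda Q\geq\frac\rho2h$. We integrate these against $Q^3$. The upper bound on $\cJ$ follows from \eqref{point} and \eqref{hint}.\qedhere
\end{itemize}
\end{proof}

The next lemma is the only place where \eqref{H} is used. It plays the role of the lower bound on the tail of $Q$ on the obstacle in \cite{DLR}.

\begin{lem}\label{L:cap}
Let $\Omega$ satisfy \eqref{H}, and let $\omega=(\Omega-X)/\lambda$ with $X\in\R^2$ and $\lambda>0$. Then
\[
e^{-3\rho}\leq C\,\cI\,\log(2+\lambda/r_0).
\]
\end{lem}

\begin{proof}
Take $z\notin\omega$ with $|z|=\rho$, and let $D_r$ be the disc of center $z$ and radius $r$. Set $r_1=\min(1,r_0/(2\lambda))$. By \eqref{H}, each circle $\partial D_r$ with $r<r_1$ meets $\R^2\setminus\omega$. The Poincar\'e inequality on these circles gives $\|\varphi\|_{L^2(D_{r_1})}\leq Cr_1\|\nabla\varphi\|_{L^2(D_{r_1})}$ for $\varphi\in C_c^\infty(\omega)$. The averages of $\varphi$ on $D_{r_1}$ and $D_1$ differ by at most $C\log(2/r_1)^{1/2}\|\nabla\varphi\|_{L^2(D_1)}$. Therefore
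\[
\|\varphi\|_{L^2(D_1)}^2\leq C\log(2/r_1)\|\nabla\varphi\|_{L^2(D_1)}^2 .
\]
Since $Q-h\in H^1_0(\omega)$, this applies by density to $\varphi=1-h/Q$. Using \eqref{Qdecay}, we obtain $1\leq C\log(2/r_1)\|h/Q\|_{H^1(D_1)}^2\leq C\log(2/r_1)e^{3\rho}\cI$.
\end{proof}

\section{Modulation}\label{S:mod}

Given $\lambda>0$, $X,\beta\in\R^2$, $\gamma\in\R$ and a small $b\in\R$, we write
\begin{equation}\label{decomp}
u(x)=\frac{e^{i\gamma}}\lambda\,(e^{i\Theta}v)\Big(\frac{x-X}\lambda\Big),\qquad\Theta(y)=\beta\cdot y-\frac b4|y|^2,
\end{equation}
and we set
\[
v=P_b+w,\qquad\eps=e^{i\Theta}w .
\]
The function $\eps$ is in $H^1$. The gradients of $v$ and $w$ will only be used against exponentially decaying functions. From now on $\rho,G,\Pi,h,\cI,\cJ$ refer to $\omega=(\Omega-X)/\lambda$.

Consider the seven test functions
\[
\mathcal T=\{|y|^2P,\ y_jP,\ i\Lambda P,\ i\partial_jP,\ i\Lambda^2P:\ j=1,2\}.
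\]
We impose the conditions
\begin{equation}\label{orth}
(v,\phi-\Pi\phi)=(P,\phi)\quad\text{for all }\phi\in\mathcal T .
\end{equation}
If there were no boundary, they would read $(w,\phi)=0$. By \eqref{Pb}, for $\phi\in\mathcal T$ the functions $\phi$, $\Lambda\phi$, $\nabla\phi$ and $\partial_b\phi$ are $O(Q^\theta)$, so \eqref{point} applies to them.

\begin{lem}\label{L:mod}
For every small $\eta>0$ there is $\eta'>0$, independent of $\Omega$, with the following property. Let $u$ solve \eqref{NLS} on an interval, and assume that for each $t$ in this interval there are $\lambda_0,X_0,\gamma_0$ with
\begin{equation}\label{tube}
\|e^{-i\gamma_0}\lambda_0u(t,\lambda_0\cdot+X_0)-Q\|_{H^1}\leq\eta',\qquad\dist(X_0,\R^2\setminus\Omega)\geq\lambda_0/\eta' .
\end{equation}
Then there are $C^1$ functions $\lambda,X,\gamma,b,\beta$ of $t$ such that \eqref{orth} holds and
\begin{equation}\label{small}
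\|\eps\|_{H^1}+|b|+|\beta|+1/\rho\leq\eta .
\end{equation}
\end{lem}

\begin{proof}\leavevmode
\begin{itemize}
\step1 Dependence of the projection on the parameters.

Write $f^\sharp(x)=\lambda^{-1}f((x-X)/\lambda)$. By \eqref{proj},
\[
(\phi-\Pi\phi)^\sharp=(\lambda^{-2}-\Delta_\Omega)^{-1}(\lambda^{-2}-\Delta)\phi^\sharp,
\]
where $\Delta_\Omega$ is the Dirichlet Laplacian of the fixed set $\Omega$. For $\phi\in\mathcal T$ this is a $C^1$ function of $(\lambda,X,b)$ with values in $H^1_0(\Omega)$. If the parameters depend on a variable $s$, then $\partial_s(f^\sharp)=(Df)^\sharp$, where
\[
D=\partial_s-\frac{\lambda_s}\lambda\Lambda-\frac{X_s}\lambda\cdot\nabla .
\]
Differentiating the resolvent, we find $D\Pi\phi=\Pi D\phi+2\frac{\lambda_s}\lambda G\Pi\phi$. By \eqref{point},
\begin{equation}\label{DPi}
|D\Pi\phi|\leq C\Big(\frac{|\lambda_s|+|X_s|}\lambda+|b_s|\Big)h^\theta .
\end{equation}
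These exponential bounds allow us to multiply by the phase. Thus $e^{i\gamma}(e^{i\Theta}(\phi-\Pi\phi))^\sharp$ depends on the parameters continuously in $H^1_0(\Omega)$, and in a $C^1$ way in $L^2$. Its scalar product with $u(t)$ is the left-hand side of \eqref{orth}. Since $u\in C^1(H^{-1}(\Omega))$, this quantity is jointly $C^1$ in $t$ and the parameters.

\step2 Solution of \eqref{orth}.

Fix $t$. After rescaling and translating $\Omega$ and changing the phase, we may assume that $(\lambda_0,X_0,\gamma_0)=(1,0,0)$. Let $p=(\log\lambda,X,\gamma,b,\beta)$ range over a small fixed ball centered at $0\in\R^7$. There $\rho\geq1/(2\eta')$. The system \eqref{orth} is
\[
(v-P,\phi)-(v,\Pi\phi)=0,\qquad\phi\in\mathcal T.
\]
By \eqref{point}, \eqref{DPi} and \eqref{hint}, the second term has $C^1$ norm in $p$ at most $C\sup_p\cI^{1/4}$. This tends to $0$ with $\eta'$ by \eqref{sign}.

The first term is within $C\eta'$, in $C^1$, of the same expression for $u=Q$. The latter vanishes at $p=0$. At that point the derivatives of $v-P$ with respect to $\log\lambda$, $X_j$, $b$, $\beta_j$, $\gamma$ are
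\[
\Lambda Q,\qquad\partial_jQ,\qquad\tfrac i4|y|^2Q,\qquad-iy_jQ,\qquad-iQ .
\]
Their scalar products with the elements of $\mathcal T$ form a triangular matrix, by parity and $(Q,\Lambda Q)=0$. The matrix is invertible because
\begin{equation}\label{pairs}
(\Lambda Q,|y|^2Q)=-\|yQ\|_{L^2}^2,\quad(\partial_jQ,y_jQ)=-\tfrac12\|Q\|_{L^2}^2,\quad(Q,\Lambda^2Q)=-\|\Lambda Q\|_{L^2}^2 .
\end{equation}
Hence \eqref{orth} has exactly one solution in the ball, and this solution tends to $0$ with $\eta'$. This gives \eqref{small}.

Two sets of parameters satisfying \eqref{orth} and \eqref{small} are close to each other, so they coincide, with $\gamma$ taken modulo $2\pi$. The regularity in $t$ follows from Step 1 and the implicit function theorem.\qedhere
\end{itemize}
\end{proof}

In the rest of this section $u$ is as in Lemma \ref{L:mod}. We write $E=E[u]$ and $E_+=\max(E,0)$. The letter $\delta$ denotes a positive quantity that tends to $0$ with $\eta$, uniformly in $u$ and $\Omega$. The constants $C,c$ do not depend on $\eta$. Note that $\|\nabla u(t)\|_{L^2}\approx1/\lambda(t)$.

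We use the time $s$ given by $ds=dt/\lambda^2$, and we set $\cN=\cN(\eps)$ and
\begin{equation}\label{defZ}
\cZ^2=\cN^2+|\beta|^2+\cJ+\lambda^2|E|,\qquad\Gamma=b^2\cI^{1/6}+e^{-c_1/|b|}.
\end{equation}
Since $\lambda^2E=E[e^{i\Theta}P+\eps]$ and $E[Q]=0$, \eqref{sign} and \eqref{small} give
\begin{equation}\label{Zsmall}
\cI\leq\cZ^2\leq\delta,\qquad\Gamma\leq\delta b^2 .
\end{equation}
As $|\nabla w|\leq|\nabla\eps|+\langle y\rangle|\eps|$, the bound \eqref{hardy} also gives $\|e^{-\kappa|y|}w\|_{H^1}\leq C_\kappa\cN$.

Define $m=(m_1,\dots,m_5)$ by
\begin{gather*}
m_1=\frac{\lambda_s}\lambda+b,\qquad m_2=\frac{X_s}\lambda-2\beta,\qquad m_3=b_s-2bm_1,\\
m_4=-\beta_s+m_1\beta-\frac b2\frac{X_s}\lambda,\qquad m_5=1-\gamma_s-|\beta|^2+\beta\cdot\frac{X_s}\lambda,
\end{gather*}
and let
\[
A=m_1\Lambda+m_2\cdot\nabla,\qquad Y=b\Lambda-2\beta\cdot\nabla,\qquad q=\frac{m_3}4|y|^2+m_4\cdot y+m_5 .
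\]
Then $D=\partial_s+Y-A$. Inserting \eqref{decomp} in \eqref{NLS}, we obtain, weakly in $\omega$,
\begin{equation}\label{eqv}
Dv=Yv+iF,\qquad F=\Delta v-v+|v|^2v+\Big(\frac{b^2}4|y|^2+q\Big)v .
\end{equation}
The next lemma shows that the boundary enters the modulation equations, to leading order, only through the term $(P^3,\Pi f)$.

\begin{lem}\label{L:test}
For $\phi\in\mathcal T$ we have $|(w,\phi)|\leq\delta\cZ$. If $f\in\{|y|^2P,y_jP\}$, then
\begin{equation}\label{eqR}
(AP,f)+(w_2,L_-^bf)=O\big(\cZ^2+|m|\cZ+|bb_s|+\Gamma\big).
\end{equation}
If $f\in\{\Lambda P,\partial_jP,\Lambda^2P\}$, then
\begin{equation}\label{w2}
|(w_2,f)|\leq C\cI^{1/4}\cZ
\end{equation}
and
\begin{multline}\label{eqI}
(qv_1,f)-(w_1,L_+^bf)+\big(P(3w_1^2+w_2^2),f\big)-(w_2,Af)-(P^3,\Pi f)\\
=O\big(\delta\cZ^2+\delta|m|\cZ+\Gamma\big).
\end{multline}
\end{lem}

\begin{proof}\leavevmode
\begin{itemize}
\step1 Terms that contain $\Pi\phi$.

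By \eqref{hint},
\begin{equation}\label{B}
\int\langle y\rangle^2(|P|+|\nabla P|)h^\theta\leq C\cI^{2/3},\qquad\int\langle y\rangle^2(|w|+|\nabla w|)h^\theta\leq C\cI^{1/4}\cN .
\end{equation}
Both quantities are $O(\cI^{1/6}\cZ)$. Condition \eqref{orth} says that $(w,\phi)=(v,\Pi\phi)$. This gives the first assertion. It also gives \eqref{w2}, since $v_2=w_2$. Next,
\begin{multline}\label{NLb}
\int\big||v|^2v-P^3\big|\,|\Pi\phi|\leq C\int(Q^{9/5}|w|+|w|^3)h^\theta\\
\leq C\cN\|Q^{3/2}h^\theta\|_{L^2}+C\cN^3\leq C\|h\|_{L^\infty}^{2/5}\,\cI^{1/2}\cN+C\cN^3\leq\delta\cZ^2 .
\end{multline}

\step2 Differentiation of \eqref{orth}.

Let $\psi=\phi-\Pi\phi$. Testing the equation $(1-\Delta)\psi=(1-\Delta)\phi$ against $e^{\min(|y|,n)}\psi$ and letting $n\to\infty$, we see that $e^{|y|/2}\psi\in H^1$. Thus all the integrals below converge.

If $\chi\in C_c^\infty(\R^2)$, then $i\chi v\in H^1_0(\omega)$, so $(i\chi v,\Pi\phi)_{H^1}=0$. Removing the cutoff gives
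\[
(iv,\psi)_{H^1}=(iv,\phi)_{H^1}=(iv,\phi-\Delta\phi).
\]
Hence the term $\Delta v-v$ in \eqref{eqv}, tested against $\psi$, gives exactly its Euclidean value.

We now use $\frac d{ds}(v,\psi)=\langle Dv,\psi\rangle+(v,D\psi)$, which is the product rule in the variable $x$, together with $(Yv,\phi)+(v,Y\phi)=0$. We find
\begin{equation}\label{master}
(iF,\phi)-(v,A\phi)+b_s(w,\partial_b\phi)-b_s(\partial_bP,\phi)=(i|v|^2v,\Pi\phi)+\mathcal R .
\end{equation}
Here the Laplacian in $F$ is moved onto $\phi$, the integrals are over $\R^2$, and
\[
\mathcal R=\Big(Yv+i\big(\tfrac{b^2}4|y|^2+q\big)v,\Pi\phi\Big)+(v,D\Pi\phi).
\]
By \eqref{DPi}, \eqref{B} and $|b_s|\leq C|m|$,
\[
|\mathcal R|\leq C(|b|+|\beta|+|m|)\,\cI^{1/6}\cZ\leq\delta\cZ^2+\delta|m|\cZ+C\Gamma .
\]
By \eqref{NLb}, the right-hand side of \eqref{master} is $(iP^3,\Pi\phi)+O(\delta\cZ^2+\delta|m|\cZ+\Gamma)$.

\step3 Conclusion.

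We expand
\[
F=\Psi-L_+^bw_1-iL_-^bw_2+P(2|w|^2+w^2)+|w|^2w+qv .
\]
In \eqref{master}, the term $\Psi$ contributes $O(\Gamma)$, the cubic term contributes $O(\cN^3)$, and $b_s(w,\partial_b\phi)=O(|b||m|\cN)$.

If $\phi=f$ is real, then $(iP^3,\Pi\phi)=0$ and $-(v,Af)=(AP,f)+O(|m|\cN)$, which gives \eqref{eqR}. If $\phi=if$, then $(\partial_bP,\phi)=0$, and we get \eqref{eqI}.\qedhere
\end{itemize}
\end{proof}

\begin{prop}[Virial estimate]\label{P:vir}
If $\eta$ is small enough, then
\begin{equation}\label{m12}
|m_1|+|m_2|\leq C(\cZ^{3/2}+b^2)
\end{equation}
and
\begin{equation}\label{vir}
b_s-|bm_1|\geq c\cZ^2-C\lambda^2E_+-C\Gamma .
\end{equation}
\end{prop}

\begin{proof}\leavevmode
\begin{itemize}
\step1 A first bound on $m$.

The terms $(AP,f)$ and $(qP,f)$ in \eqref{eqR} and \eqref{eqI} form a triangular linear system in $m$. It is invertible by \eqref{pairs}, which also holds with $P$ in place of $Q$. By \eqref{hint},
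\begin{equation}\label{P3}
|(P^3,\Pi f)|\leq C\cI^{2/3}\leq\delta\cZ .
\end{equation}
All the other terms are $O(\cZ+\Gamma+\delta|m|)$. Hence $|m|\leq C(\cZ+\Gamma)$. In particular, the right-hand side of \eqref{eqI} is $O(\delta\cZ^2+\Gamma)$.

\step2 Conservation of the energy.

We expand $2\lambda^2E=2E[e^{i\Theta}P+\eps]$ in powers of $\eps$. By \eqref{id3}, the constant term is $|\beta|^2\|P\|_{L^2}^2+O(\Gamma)$. The linear term is
\[
2\Big(w,\,-P+\frac{b^2}2|y|^2P-\Psi+(|\beta|^2-b\beta\cdot y)P+iYP\Big).
\]
By \eqref{w2}, $|(w_2,YP)|\leq C(|b|+|\beta|)\cI^{1/4}\cZ\leq\delta\cZ^2+C\Gamma$. The cubic and quartic terms are $O(\delta\cN^2)$, since $\int|\eps|^4\leq C\|\eps\|_{L^2}^2\|\nabla\eps\|_{L^2}^2$. Therefore
\begin{multline}\label{energy}
(w_1,2P-b^2|y|^2P)=-2\lambda^2E+|\beta|^2\|Q\|_{L^2}^2+\int|\nabla\eps|^2\\
-\int P^2(3w_1^2+w_2^2)+O(\delta\cZ^2+\Gamma).
\end{multline}
In particular, $|(w_1,P)|\leq\delta\cZ+C\Gamma$. Since $|w-\eps|\leq\delta\langle y\rangle^2|\eps|$, this bound, \eqref{Pb} and Lemma \ref{L:test} give
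\begin{equation}\label{almost}
|(\eps,\phi)|\leq\delta\cZ+C\Gamma\quad\text{for all }\phi\in\mathcal S .
\end{equation}

\step3 The equation for $m_3$.

Take $f=\Lambda P$ in \eqref{eqI}. We have $(qP,\Lambda P)=-\frac14m_3\|yP\|_{L^2}^2$. By \eqref{Pb}, \eqref{point} and \eqref{hint},
\[
-(P^3,\Pi\Lambda P)=\cJ+O(b^2\cI^{2/3})=\cJ+O(\Gamma).
\]
By \eqref{id1}, the term $-(w_1,L_+^b\Lambda P)$ equals the left-hand side of \eqref{energy} up to $O(\Gamma)$. We replace $P$ by $Q$ and $w$ by $\eps$ in the localized quadratic terms, at the cost $\delta\cN^2$. This gives
\begin{multline}\label{m3}
\frac{m_3}4\|yP\|_{L^2}^2=-2\lambda^2E+|\beta|^2\|Q\|_{L^2}^2+\cJ+H(\eps)\\
+(qw_1,\Lambda P)-(w_2,A\Lambda P)+O(\delta\cZ^2+\Gamma).
\end{multline}
With Step 1, it follows that $|m_3|\leq C(\cZ^2+\Gamma)$.

\step4 The other parameters.

In \eqref{eqR} we use \eqref{id2}, \eqref{w2} and $b_s=m_3+2bm_1$. We obtain
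\begin{equation}\label{m12b}
|m_1|+|m_2|\leq C\big(\cZ^2+\cI^{1/4}\cZ+\Gamma\big).
\end{equation}
By \eqref{Zsmall}, this proves \eqref{m12}.

Next take $f=\partial_jP$ and $f=\Lambda^2P$ in \eqref{eqI}. Using $L_+\partial_jQ=0$, \eqref{P3} and the bound on $m_3$, we get
\[
m_4=O(\delta\cZ+\Gamma),\qquad m_5=-\frac{(\eps_1,L_+\Lambda^2Q)}{\|\Lambda Q\|_{L^2}^2}+O(\delta\cZ+\Gamma).
\]

\step5 Conclusion.

By Steps 3 and 4, $m_1,\dots,m_4$ are $O(\delta\cZ+\Gamma)$. Thus
\[
H(\eps)+(qw_1,\Lambda P)-(w_2,A\Lambda P)=\widetilde H(\eps)+O(\delta\cZ^2+\Gamma).
\]
Lemma \ref{L:coer} and \eqref{almost} give $\widetilde H(\eps)\geq c\cN^2-\delta\cZ^2-C\Gamma$. Since $-2E=2|E|-4E_+$, the identity \eqref{m3} yields
\[
m_3\geq c\cZ^2-C\lambda^2E_+-C\Gamma .
\]
Finally $b_s=m_3+2bm_1$, and \eqref{m12b} gives $|bm_1|\leq\delta\cZ^2+C\Gamma$. This proves \eqref{vir}.\qedhere
\end{itemize}
\end{proof}

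\section{Blow-up}\label{S:blow}

This section contains the proofs of Theorems \ref{T:1} and \ref{T:2}. We fix an absolute constant $\eta$, small enough for Proposition \ref{P:vir} and for the estimates below. We then take $\eta'$ from Lemma \ref{L:mod}. The constants $\alpha_0$ and $c_0$ are chosen last, in the next lemma.

\begin{lem}\label{L:tube}
Let $\alpha_0$ and $c_0$ be small enough. Under the assumptions of Theorem \ref{T:1}, \eqref{tube} holds on $[0,T)$, and $\lambda$ is bounded. Under the assumptions of Theorem \ref{T:2}, \eqref{tube} holds on some interval $[t_0,T)$.
\end{lem}

\begin{proof}
Suppose that Lemma \ref{L:close} applies to $u(t)$. The rescaled function belongs to $H^1_0(\omega_0)$, where $\omega_0=(\Omega-X_0)/\lambda_0$. Hence the quantity $\cI$ associated with $\omega_0$ is at most $C\alpha$. By Lemma \ref{L:cap}, the number $\rho_0=\dist(X_0,\R^2\setminus\Omega)/\lambda_0$ satisfies
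\begin{equation}\label{rho0}
e^{-3\rho_0}\leq C\alpha\log(2+\lambda_0/r_0).
\end{equation}
It suffices to make the right-hand side small.

In the case of Theorem \ref{T:1}, Lemma \ref{L:close} applies at all times. By \eqref{GN}, $M[u]\geq M[Q]$ and $|E|\leq C\|\nabla u\|_{L^2}^2$. So
\[
\lambda_0^{-2}\approx\|\nabla u(t)\|_{L^2}^2\geq c\,(\mu(\Omega)+|E|)>0 .
\]
Thus $\lambda_0$ is bounded, and so is $\lambda\approx\lambda_0$. By \eqref{hyp}, the right-hand side of \eqref{rho0} is at most $C(\alpha_0+c_0)$.

In the case of Theorem \ref{T:2}, $\|\nabla u(t)\|_{L^2}\to\infty$. For $t$ close to $T$, Lemma \ref{L:close} applies with $\alpha=\alpha_0$, and $\lambda_0\leq r_0$. The right-hand side of \eqref{rho0} is then at most $C\alpha_0$.
\end{proof}

From now on $u$ is decomposed as in Lemma \ref{L:mod} on an interval $[t_0,T)$, where $T\leq\infty$ is the maximal time, and $s=0$ at $t_0$. By \eqref{m12},
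\begin{equation}\label{speed}
|\lambda_s|+|X_s|\leq C\lambda(\cZ+|b|)\leq\lambda .
\end{equation}
The variable $s$ ranges over $[0,\infty)$. Indeed, otherwise $\lambda$ would stay between two positive constants, so that $T$ would be finite and $\|\nabla u\|_{L^2}$ bounded. Note also that $\cZ>0$, by Lemma \ref{L:cap}.

\subsection{Control of the scaling parameter}\label{SS:scale}
By \eqref{vir} and $\Gamma\leq\delta b^2$, there is an absolute constant $K$ such that
\begin{equation}\label{star}
b_s-|bm_1|\geq c\cZ^2-\frac1{16}\big(b^2+K^2\lambda^2E_+\big).
\end{equation}
We have $\lambda(b/\lambda)_s=b_s-bm_1+b^2$. Therefore
\begin{equation}\label{mono}
|b|\geq K\lambda\sqrt{E_+}\quad\Longrightarrow\quad b_s\geq c\cZ^2-\frac{b^2}8\quad\text{and}\quad\Big(\frac b\lambda\Big)_s>0 .
\end{equation}

\begin{lem}\label{L:scale}
If $|b|>K\lambda\sqrt{E_+}$ on $[s_1,s_2]$, then
\[
\Big|\log\frac{\lambda(s_2)}{\lambda(s_1)}+\int_{s_1}^{s_2}b\,ds\Big|\leq1+\frac12\int_{s_1}^{s_2}|b|\,ds .
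\]
\end{lem}

\begin{proof}
The left-hand side is $|\int m_1\,ds|$. We have $\cZ^{3/2}\leq|b|^{3/2}+|b|^{-1/2}\cZ^2$. By \eqref{m12} and \eqref{mono},
\[
|m_1|\leq C|b|^{3/2}+C|b|^{-1/2}\big(b_s+b^2/8\big).
\]
Since $0<|b|\leq\eta$, integration gives $\int|m_1|\,ds\leq C\eta^{1/2}\big(1+\int|b|\,ds\big)$.
\end{proof}

The behavior of $u$ depends on whether the following condition holds:
\begin{equation}\label{trigger}
b(s_0)>K\lambda(s_0)\sqrt{E_+}\quad\text{for some }s_0\geq0 .
\end{equation}

\begin{lem}\label{L:trigger}
Under the assumptions of Theorem \ref{T:1}, \eqref{trigger} holds.
\end{lem}

\begin{proof}
Here $E_+=0$, so $b/\lambda$ is strictly increasing by \eqref{mono}. If \eqref{trigger} fails, then $b<0$ on $[0,\infty)$. Lemma \ref{L:scale} gives
\[
\log\frac{\lambda(s)}{\lambda(0)}\geq\frac12\int_0^s|b|-1 .
\]
Hence $\lambda$ is bounded from below. As $\lambda$ is also bounded from above, $\int_0^\infty|b|<\infty$. By \eqref{mono}, $\int_0^\infty\cZ^2<\infty$, so $\cZ(s_n)\to0$ along a sequence.

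By \eqref{defZ} and \eqref{Zsmall}, $E=0$ and $\cI(s_n)\to0$. By Lemma \ref{L:cap}, $\rho(s_n)\to\infty$. Thus $\Omega$ contains discs of radius $\lambda(s_n)\rho(s_n)\to\infty$, and $\mu(\Omega)=0$. This contradicts \eqref{hyp}.
\end{proof}

\begin{lem}\label{L:finite}
Assume \eqref{trigger}. Then $b>K\lambda\sqrt{E_+}$ on $[s_0,\infty)$, the time $T$ is finite, and for large $s$,
\begin{equation}\label{poly}
b(s)\geq1/s,\qquad\lambda(s)\leq C_us^{-4},\qquad T-t\leq C_us^{-7}.
\end{equation}
\end{lem}

\begin{proof}
The first assertion follows from \eqref{mono}. Then $(1/b)_s\leq1/8$, so $b\geq8/(s+C_u)$ for $s\geq s_0$. Lemma \ref{L:scale} gives the bound on $\lambda$, and $T-t=\int_s^\infty\lambda^2$.
\end{proof}

\subsection{Control of the translation parameter}\label{SS:trans}
We show that from a suitable time on, the soliton travels at most a fixed multiple of its width. This is less than its distance to the boundary.

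\begin{prop}\label{P:int}
Assume \eqref{trigger}. Then $X(s)$ converges to a point $X_*\in\Omega$ as $s\to\infty$.
\end{prop}

\begin{proof}
Let $b^*=\sup_{s\geq s_0}b(s)$, and choose $s_1\geq s_0$ with $b(s_1)\geq b^*/2$. For $s\geq s_1$ set $\tau(s)=\int_{s_1}^sb$. By \eqref{poly}, $\tau\to\infty$. By \eqref{mono}, $(\log b)_s\geq-b/8$. Together with Lemma \ref{L:scale}, this gives
\[
b\geq\tfrac12b^*e^{-\tau/8},\qquad\lambda\leq e\,\lambda(s_1)\,e^{-\tau/2}.
\]
Since $d\tau=b\,ds$, we obtain
\[
\int_{s_1}^\infty e^{-\tau/2}\,ds\leq\frac2{b^*}\int_0^\infty e^{-3\tau/8}\,d\tau\leq\frac6{b^*}.
\]
An integration by parts gives
\[
\int_{s_1}^\infty e^{-\tau/2}(b_s+b^2)\,ds=-b(s_1)+\frac32\int_{s_1}^\infty e^{-\tau/2}b^2\,ds\leq3b^* .
\]
By \eqref{mono}, $(\cZ+b)^2\leq C(b_s+b^2)$. Hence \eqref{speed} and the Cauchy--Schwarz inequality yield
\[
\int_{s_1}^\infty|X_s|\,ds\leq C\lambda(s_1)\int_{s_1}^\infty e^{-\tau/2}(\cZ+b)\,ds\leq C\lambda(s_1),
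\]
where $C$ does not depend on $\eta$. So $X$ has a limit $X_*$, and $|X_*-X(s_1)|\leq C\lambda(s_1)$. On the other hand, \eqref{small} gives $\dist(X(s_1),\R^2\setminus\Omega)\geq\lambda(s_1)/\eta$. For $\eta<1/C$ we conclude that $X_*\in\Omega$.
\end{proof}

\subsection{Blow-up rates}\label{SS:rate}

\begin{prop}\label{P:loglog}
Assume \eqref{trigger}. Then \eqref{loglog} holds for $t$ close to $T$.
\end{prop}

\begin{proof}
All the estimates in this proof are for large $s$. By Proposition \ref{P:int}, $\rho\geq c_u/\lambda$. So $\cI^{1/6}\leq C_u\lambda^2$ by \eqref{sign}, and \eqref{vir} gives
\[
b_s\geq-C_u\lambda^2-Ce^{-c_1/b}.
\]
With this value of $C_u$, set $\tilde b=b-C_u(T-t)$. By \eqref{poly}, $b/2\leq\tilde b\leq b$. Hence $\tilde b_s\geq-Ce^{-c_1/(2\tilde b)}$, and
\[
\frac d{ds}e^{c_1/(4\tilde b)}\leq C\tilde b^{-2}e^{-c_1/(4\tilde b)}\leq C .
\]
It follows that $b\geq c/\log s$. By Lemma \ref{L:scale},
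\[
T-t=\int_s^\infty\lambda^2(\sigma)\,d\sigma\leq C\lambda^2(s)\int_s^\infty\exp\Big(-c\,\frac{\sigma-s}{\log\sigma}\Big)d\sigma\leq C\lambda^2(s)\log s,
\]
where the last integral is estimated by splitting it at $\sigma=s^2$.

The same lemma gives $\lambda(s)\leq C_ue^{-cs/\log s}$. So $T-t\leq e^{-\sqrt s}$, that is, $\log s\leq2\log|\log(T-t)|$. Since $\|\nabla u\|_{L^2}\approx1/\lambda$, \eqref{loglog} follows.
\end{proof}

\begin{prop}\label{P:conf}
Assume that $T<\infty$ and that \eqref{trigger} fails. Then $X$ converges to a point $X_*\in\overline\Omega$, and for $t$ close to $T$,
\begin{equation}\label{conf}
\lambda+|X-X_*|\leq C_u(T-t),\qquad\rho\geq c\,|\log(T-t)| .
\end{equation}
\end{prop}

\begin{proof}
We have $b/\lambda\leq K\sqrt{E_+}$ for all $s$. By \eqref{mono}, $b/\lambda$ increases whenever it is below $-K\sqrt{E_+}$. So $|b|\leq C_u\lambda$. Since $T<\infty$, both $\lambda$ and $b$ tend to $0$. Integrating \eqref{star}, we get
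\begin{equation}\label{intZ}
\int_s^\infty\cZ^2\,d\sigma\leq C_u\big(\lambda(s)+T-t\big).
\end{equation}
By \eqref{speed}, the Cauchy--Schwarz inequality and $\int_s^\infty\lambda^2=T-t$,
\[
\lambda(s)\leq\int_s^\infty\big(|\lambda_s|+|X_s|\big)\,d\sigma\leq C_u(T-t)+C_u(T-t)^{1/2}\big(\lambda(s)+T-t\big)^{1/2}.
\]
This gives first $\lambda\leq C_u(T-t)$, and then the convergence of $X$ and the bound on $|X-X_*|$. As $X(s)\in\Omega$, the limit belongs to $\overline\Omega$.

By \eqref{speed}, $\rho(\sigma)\leq e(\rho(s)+e)\leq4\rho(s)$ for $\sigma\in[s,s+1]$. For large $s$ we have $\lambda\leq r_0$, so Lemma \ref{L:cap} gives $\cZ^2(\sigma)\geq\cI(\sigma)\geq ce^{-12\rho(s)}$ on this interval. Now \eqref{intZ} yields $e^{-12\rho(s)}\leq C_u(T-t)$, which gives the second bound in \eqref{conf}.
\end{proof}

\subsection{Conclusion}\label{SS:end}
Suppose that $\lambda\to0$ and $X\to X_*$. Then \eqref{decomp} and \eqref{small} show that for every $R>0$,
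\[
\liminf_{t\to T}\int_{|x-X_*|<R}|u(t)|^2\geq M[Q]-\delta>\frac12M[u].
\]
Thus $u$ concentrates at $X_*$.

\begin{proof}[Proof of Theorem \ref{T:1}]
By Lemmas \ref{L:tube} and \ref{L:trigger}, the decomposition exists on $[0,T)$ and \eqref{trigger} holds. Lemma \ref{L:finite} gives $T<\infty$, Proposition \ref{P:int} gives $X_*\in\Omega$, and Proposition \ref{P:loglog} gives \eqref{loglog}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
By Lemma \ref{L:tube}, the decomposition exists on some interval $[t_0,T)$. If \eqref{trigger} holds, Propositions \ref{P:int} and \ref{P:loglog} give the first alternative. If it fails, Proposition \ref{P:conf} gives the second one.

If $X_*\in\partial\Omega$, then we are in the second case, and $\lambda\rho\leq|X-X_*|$. By \eqref{conf}, $\lambda\leq C_u(T-t)/|\log(T-t)|$, which is \eqref{bdryrate}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sharp}]
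Radial data give radial solutions, by uniqueness. Since $|x|\geq1$ in $\Omega$, radial functions in $H^1_0(\Omega)$ satisfy $\|u\|_{L^\infty}^2\leq C\|u\|_{L^2}\|\nabla u\|_{L^2}$. Hence
\[
2E[u]\geq\|\nabla u\|_{L^2}^2-CM[u]^{3/2}\|\nabla u\|_{L^2},
\]
and all radial solutions are global and bounded in $H^1_0(\Omega)$. It remains to choose the data.

Let $L=e^{C_1/\alpha}$ with $C_1$ large. Let $\chi$ be the continuous radial function that vanishes for $|y|\leq1/L$ and $|y|\geq2L$, equals $1$ for $L^{-1/2}\leq|y|\leq L$, and is affine in $\log|y|$ on the two remaining annuli. Then
\[
\|(1-\chi)Q\|_{H^1}^2\leq\frac C{\log L}=\frac{C\alpha}{C_1},\qquad M[\chi Q]=M[Q]+O(1/L).
\]
Choose $a=1+O(\alpha)$ such that $U=a\chi Q$ has mass $M[Q]+\alpha$. Since $Q$ is a critical point of $E+\frac12M$ and $E[Q]=0$,
\[
E[U]=-\frac\alpha2+O(\|U-Q\|_{H^1}^2)=-\frac\alpha2+O\Big(\alpha^2+\frac\alpha{C_1}\Big)\leq-\frac\alpha4 .
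\]
The function $u_0(x)=L^{-1}U(x/L)$ is radial, Lipschitz and supported in $\{1\leq|x|\leq2L^2\}$. It has mass $M[Q]+\alpha$ and energy at most $-\alpha/(4L^2)$. The proposition follows with $C_0=3C_1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba}
{\sc Banica, V.}
\newblock Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain.
\newblock {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3} (2004), 139--170.

\bibitem{BGT}
{\sc Burq, N., G\'erard, P., and Tzvetkov, N.}
\newblock Two singular dynamics of the nonlinear Schr\"odinger equation on a plane domain.
\newblock {\em Geom. Funct. Anal. 13} (2003), 1--19.

\bibitem{Caz}
{\sc Cazenave, T.}
\newblock {\em Semilinear Schr\"odinger equations}, vol.~10 of {\em Courant Lecture Notes in Mathematics}.
\newblock American Mathematical Society, 2003.

\bibitem{DLR}
{\sc Duyckaerts, T., Landoulsi, O., and Roudenko, S.}
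\newblock Threshold solutions in the focusing 3D cubic NLS equation outside a strictly convex obstacle.
\newblock {\em J. Funct. Anal. 282} (2022), 109326.

\bibitem{FMR}
{\sc Fibich, G., Merle, F., and Rapha\"el, P.}
\newblock Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation.
\newblock {\em Phys. D 220} (2006), 1--13.

\bibitem{Ka}
{\sc Kavian, O.}
\newblock A remark on the blowing-up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations.
\newblock {\em Trans. Amer. Math. Soc. 299} (1987), 193--203.

\bibitem{Kw}
{\sc Kwong, M.~K.}
\newblock Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$.
\newblock {\em Arch. Rational Mech. Anal. 105} (1989), 243--266.

\bibitem{La}
{\sc Landoulsi, O.}
\newblock On blow-up solutions to the nonlinear Schr\"odinger equation in the exterior of a convex obstacle.
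\newblock {\em Dyn. Partial Differ. Equ. 19} (2022), 1--22.

\bibitem{MR03}
{\sc Merle, F., and Rapha\"el, P.}
\newblock Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation.
\newblock {\em Geom. Funct. Anal. 13} (2003), 591--642.

\bibitem{MR05}
{\sc Merle, F., and Rapha\"el, P.}
\newblock The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation.
\newblock {\em Ann. of Math. (2) 161} (2005), 157--222.

\bibitem{MR06}
{\sc Merle, F., and Rapha\"el, P.}
\newblock On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation.
\newblock {\em J. Amer. Math. Soc. 19} (2006), 37--90.

\bibitem{NW}
{\sc Ni, W.-M., and Wei, J.}
\newblock On the location and profile of spike-layer solutions to singularly perturbed semilinear Dirichlet problems.
\newblock {\em Comm. Pure Appl. Math. 48} (1995), 731--768.

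\bibitem{PR}
{\sc Planchon, F., and Rapha\"el, P.}
\newblock Existence and stability of the log-log blow-up dynamics for the $L^2$-critical nonlinear Schr\"odinger equation in a domain.
\newblock {\em Ann. Henri Poincar\'e 8} (2007), 1177--1219.

\bibitem{Ra}
{\sc Rapha\"el, P.}
\newblock Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation.
\newblock {\em Math. Ann. 331} (2005), 577--609.

\bibitem{RS}
{\sc Rapha\"el, P., and Szeftel, J.}
\newblock Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS.
\newblock {\em J. Amer. Math. Soc. 24} (2011), 471--546.

\bibitem{We83}
{\sc Weinstein, M.~I.}
\newblock Nonlinear Schr\"odinger equations and sharp interpolation estimates.
\newblock {\em Comm. Math. Phys. 87} (1983), 567--576.

\bibitem{We85}
{\sc Weinstein, M.~I.}
\newblock Modulational stability of ground states of nonlinear Schr\"odinger equations.
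\newblock {\em SIAM J. Math. Anal. 16} (1985), 472--491.

\end{thebibliography}
\end{document}
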